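\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\cG{\mathcal G}
\def\cH{\mathcal H}
\def\cL{\mathcal L}
\def\cP{\mathcal P}
\def\cW{\mathcal W}
\def\id{\mathrm{id}}
\def\Diff{\mathrm{Diff}}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dv}{div}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{question}[prop]{Question}
\newtheorem{theo}{Theorem}
\newtheorem{coro}[theo]{Corollary}
\renewcommand{\thetheo}{\Alph{theo}}

\begin{document}
\title{Open sets of diffeomorphisms with infinitely many sinks\\ in every class $C^r$, $r>2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For every real $r>2$ and every closed manifold of dimension at least $2$, we construct a nonempty open set of $C^r$-diffeomorphisms, each of which has infinitely many sinks. Thus, in these regularities, Berger's theorem on generic families holds without any genericity assumption, and for surface diffeomorphisms as well. The example is built from a planar map which simulates itself while cancelling its own perturbations.
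\end{abstract}

\section*{}
A \emph{sink} is a periodic orbit whose multipliers have modulus less than $1$. Each sink carries a physical measure, so a system with infinitely many sinks cannot be described by finitely many statistics. Newhouse \cite{Ne} found open sets of $C^r$-diffeomorphisms, $r\ge2$, in which this happens on a Baire residual subset. One could still hope that such systems are exceptional. Palis \cite{Pa} conjectured that the systems with finitely many attractors are dense. Pugh and Shub \cite{PS} conjectured finiteness at almost every parameter of a generic family. Evidence in this direction was given in \cite{TY,GK}.

Berger \cite{Be16} disproved the second conjecture. For $r>d\ge 0$ or $\infty>r=d\ge2$, he obtained an open set of $C^d$-families of $C^r$-maps in which a \emph{generic} family has infinitely many sinks at every parameter. The maps are surface endomorphisms, or diffeomorphisms in dimension at least $3$. The range of regularities was extended in \cite{Be17}, and a version for germs of families was proved in \cite{BCP}.

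Recently Berger and Biebler \cite{BB} found open sets of maps in which generic families have infinitely many sinks at almost every parameter. They treat surface endomorphisms for $2\le r\le\infty$, and diffeomorphisms in dimension at least $3$ for $2\le r<\infty$. They list as open the case of surface diffeomorphisms, the analytic case, and the existence of an open set of families which \emph{all} display the phenomenon with positive probability. For surface diffeomorphisms, Mints and Turaev \cite{MT} obtained a locally dense set of families displaying it on an open set of parameters.

We prove that the phenomenon has nonempty interior, in every dimension $\ge2$ and as soon as $r>2$. For non-integer $r$, the class $C^r$ is the usual H\"older class.

\begin{theo}\label{A}
For every $r>2$ and every closed surface $M$, some $C^\infty$-diffeomorphism has a neighborhood $\mathcal U$ in $\Diff^r(M)$ all of whose elements have infinitely many sinks.
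\end{theo}

\begin{theo}\label{B}
The same holds on every closed manifold of dimension $\ge3$, with a diffeomorphism isotopic to the identity.
\end{theo}

Hence Palis' conjecture on the density of finitely many attractors fails for every $r>2$. As $\mathcal U$ contains real analytic diffeomorphisms, the following consequence applies to analytic families too.

\begin{coro}
Let $M$ be a closed manifold of dimension $\ge2$, and let $2<r\le\infty$, $0\le d\le\infty$, $k\ge0$. The families with values in $\mathcal U$ form a nonempty open subset of $C^d([-1,1]^k,\Diff^r(M))$. Every one of them has infinitely many sinks at every parameter.
\end{coro}

Two limitations should be stated. We do not reach Newhouse's endpoint $r=2$, because our renormalization contracts by a power with exponent proportional to $r-2$. Also, on an orientable surface our examples reverse the orientation, and they are not area contracting.

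\begin{question}
Does Theorem \ref{A} hold for $r=2$? Does it hold among area contracting diffeomorphisms of the plane?
\end{question}

The aim of making a sink insensitive to the unfolding comes from the paratangencies of \cite{Be16}. Our means are borrowed from several other places. The rescaling of quadratic shears is classical near homoclinic tangencies, see \cite{Tu}. Turing machines were realized as planar maps by Moore \cite{Mo}. Reliability through self-simulation is the idea of G\'acs \cite{Ga}. Errors are cancelled by conjugation in dynamical decoupling and in dynamically corrected gates \cite{VKL,KV}, and we combine this with a rigidity argument in the style of Weil \cite{We}. Our balanced addresses are a form of secret sharing, used against leakage in \cite{ISW}.

\section*{Plan of the proof}

\paragraph{Circuits and self-correcting words}
A circuit is an injective map, defined on finitely many discs by area preserving polynomial maps called gates. Section \ref{s1} introduces circuits and states that one fixed circuit simulates all the easily computable ones. This is proved in the appendix. In section \ref{s2} we suppose that each gate makes the same divergence free error each time it is used. We find words in the gates whose errors cancel to first order, up to a change of coordinates.

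\paragraph{A circuit which simulates itself}
In section \ref{s3} we build a circuit $U$ which is one of its own renormalizations. To make the same error each time, a gate must be reused. The orbit must then remember where it is in the word, and reading this memory creates new errors. We use two memories, each of which corrects the errors made in reading the other.

\paragraph{An open set invariant by renormalization}
The renormalization turns a $C^r$-perturbation into a much larger polynomial one, plus a much smaller $C^r$-remainder. This is where $r>2$ is used. The next renormalization cancels the polynomial part, except for its divergence. The divergence is compensated by choosing among finitely many renormalizations. In section \ref{s4} we deduce that every map in an open set is infinitely renormalizable, with a sink at each level. Section \ref{s5} adds contracting directions.

\section{Circuits and notations}\label{s1}

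The pull-back of a vector field is $\psi^*X=(D\psi)^{-1}X\circ\psi$. When $\psi$ has constant Jacobian, $\dv\psi^*X=(\dv X)\circ\psi$. The canonical basis of $\R^2$ is $(e_1,e_2)$.

\paragraph{Gates}
Let $T_1,T_2$ be the translations by $e_1,e_2$, and put
\begin{gather*}
R(x,y)=(y,x),\qquad J(x,y)=(-y,x),\qquad Q(x,y)=(x,y+x^2),\\
E_c(x,y)=(x,y+cx),\qquad D_c(x,y)=(cx,y/c).
\end{gather*}
Let $\cP\ni2$ be a finite set of primes. The set $\cG$ of \emph{gates} consists of $\id$, $T_1$, $T_2$, $R$, $J$, $Q$, $E_1$, of $D_p,E_p,E_{1/p}$ for $p\in\cP$, and of the inverses of these maps. Every linear gate is a product of gates $R$ and $E_c$. A given rational matrix of determinant $\pm1$ is a product of linear gates once $\cP$ is large enough.

\paragraph{Circuits}
A \emph{circuit} consists of finitely many nodes and wires. Each node has input and output ports, each attached to a wire. A wire is attached to at most one output port and at most one input port, and it carries a copy of $\R^2$. A \emph{move} $m$ goes through a node from an input wire to an output wire. It has a domain $B_m\subset\R^2$ and a map $\gamma_m$. The \emph{types} of nodes are as follows.
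\begin{itemize}
\item A gate $\gamma$ has one input, one output and one move, with $\gamma_m=\gamma$.
\item A \emph{fork} has one input and two outputs. A \emph{join} has two inputs and one output. Each has two moves, labelled $\pm$, with $\gamma_m=\id$ and $B_m$ a small disc centered at $\pm e_1$.
\end{itemize}
The moves together define an injective map. The \emph{inverse circuit} is obtained by reversing the wires, inverting the gates and exchanging forks and joins.

A \emph{perturbation} of a circuit is a family $g$ of maps $g_m=\gamma_m\circ(\id+e_m)$, where $e_m$ is a vector field on $B_m$.

\begin{defi}
A \emph{simulation} of a circuit $X$ by a circuit $Y$ assigns to each wire $w$ of $X$ an affine isomorphism $\psi_w$ onto the plane of some wire of $Y$. It assigns to each move $m\colon w\to w'$ a path of moves $m_1,\dots,m_t$ of $Y$ between the corresponding wires. The \emph{frames} $\psi_0=\psi_w$ and $\psi_j=\gamma_{m_j}\circ\psi_{j-1}$ must satisfy
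\[\psi_{j-1}(B_m)\subset\mathrm{int}\,B_{m_j},\qquad \psi_t=\psi_{w'}\circ\gamma_m .\]
\end{defi}

To first order, a perturbation $e$ of $Y$ induces on $X$ the perturbation
\[(\cL e)_m=\sum_j\psi_{j-1}^*e_{m_j}.\]
Simulations can be composed, and their operators $\cL$ then compose.

\paragraph{A universal circuit}
Let $n$ be a large integer and $h=\lceil\sqrt n\,\rceil$. We write $A\preceq B$ when $A\le2^{o(n)}B$. Given a small $\lambda>0$, a sequence of circuits $(H_n)_n$ is \emph{regular} if the following conditions hold.
\begin{itemize}
\item Its nodes are forks and joins, with domains $\{|z\mp e_1|\le3\lambda\}$; gates $\id$, $E_c\in\cG$, $Q^{\pm1}$, with domain $\{|z|\le\lambda^{n/2}\}$; and maps $\gamma=T_i^{\pm1},R,D_\lambda^{\pm1}$, with domain $\{|z|\le2,\ |\gamma(z)|\le2\}$.
\item A fixed number of identity nodes are marked as \emph{tuning nodes}.
\item The wires have names of length $O(\log n)$. Given $n$ and a wire, an algorithm finds the adjacent nodes, with their types, marks and wires, in time polynomial in $\log n$.
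\end{itemize}

\begin{prop}\label{univ}
Given $\cP$, an integer $\nu\ge 1$ and a small $\kappa>0$, there exist a small power $\lambda$ of $1/8$ and a circuit $U$ as follows. Its gates are in $\cG$ and have domain $\{|z|\le4\}$. Its forks and joins have domains of radius $\kappa$. It has cycles $L_i,L_i'$, $1\le i\le\nu$, containing moves $\mathsf m_i,\mathsf m_i'$ respectively, each of which lies on only one of these cycles.

Let $(H_n)_n$ be regular and $n$ large. Choose, for each tuning node, integers $j_1,\dots,j_\nu\in[-10h,10h]$. Then $U$ simulates $H_n$ in such a way that:
\begin{enumerate}
\item The paths have length at most $n^2$. The frames are polynomial of degree $\le2$, with coefficients $\preceq1$. Their Jacobians are constant, with a common modulus $\succeq1$.
\item The path of a tuning node goes $11h+j_i$ times around $L_i$ and $11h-j_i$ times around $L'_i$. Apart from these turns, no path uses $\mathsf m_i$ or $\mathsf m'_i$, and the number of times that a path uses a move does not depend on the chosen integers.
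\end{enumerate}
\end{prop}

The proof is in appendix \ref{app}.

\section{Self-correcting words}\label{s2}

Let $\cH_d$ be the space of divergence free polynomial vector fields of degree $\le d$, and $\cH=\bigcup_d\cH_d$. A word $w$ in the gates is executed from left to right. The resulting map $[w]$ is its \emph{value}, and $w$ is a \emph{loop} if $[w]=\id$. When each letter is given a vector field, called its \emph{error}, we extend errors to words by
\[\err(ww')=\err(w)+[w]^*\err(w').\]

\begin{prop}\label{corr}
For every $d$ there are an integer $d'$ and a finite set of primes $\cP_d$ such that, for every $\cP\supset\cP_d$, the words below exist. They do not depend on the errors, which are arbitrary elements of $\cH_d$. The values of their prefixes have degree $\le d'$.
\begin{enumerate}
\item[(i)] Each gate $\gamma$ is the value of a nonempty word $\hat\gamma$ with $\err(\hat\gamma)=\gamma^*\xi-\xi$. Here $\xi$ is a polynomial field with constant divergence, independent of $\gamma$ and linear in the errors. It is constant if $T_1$ and $T_2$ have zero error.
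\item[(ii)] Let $F$ be an extra letter of value $\id$, and let $z_0=\pm e_1$. There is a loop $W$ with $\err(FW)=\err(WF)=0$, in which the prefix before each $F$ has as value an isometry fixing $z_0$.
\item[(iii)] Take two copies of $\cG$, with different errors, those of $T_1,T_2$ being zero. Let $\xi,\xi'$ be the fields given by (i). Let $S$ and $S^{-1}$ be extra letters of value $\id$, leading from the first copy to the second and back. There is a word $\hat S$ of value $\id$ from the first copy to the second with $\err(\hat S)=\xi'-\xi$.
\end{enumerate}
\end{prop}

In (iii), the letters $S$ and $S^{-1}$ alternate, and each gate takes its error from the current copy. The proof needs two lemmas.

\begin{lemm}\label{design}
For every $d$ there are rational orthogonal matrices $g_0=\id,g_1,\dots,g_s$, not necessarily distinct, with $\sum_i g_i^*=0$ on $\cH_d$.
\end{lemm}
\begin{proof}
An $O(2)$-invariant polynomial field is radial, so it vanishes if it is divergence free. Hence the Haar average of $g^*$ on $\cH_d$ is zero. The rational matrices are dense in $O(2)$, so a linear form which is nonnegative on all the rational $g^*$ vanishes on them. The convex cone which they generate is therefore a linear space, and it contains $-\id$. The coefficients can be taken rational, and we clear their denominators.
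\end{proof}

\begin{lemm}\label{act}
Every linear map $A\colon\cH_d\to\cH$ defined over $\Q$ is a finite sum $\sum\pm g_i^*$, where the $g_i$ are products of gates for some $\cP$.
\end{lemm}
\begin{proof}
Such sums form a ring $\mathcal R$. On constant fields, the operators $E_c^*-1$, $c\in\Q$, and $R^*$ generate all rational matrices. So $V=\mathcal R\partial_x$ is an $\mathcal R$-invariant $\Q$-vector space.

Suppose that $V$ contains a field of degree $s$. Through their Hamiltonians, the homogeneous divergence free fields of degree $s$ are the binary forms of degree $s+1$, on which $SL_2(\Q)$ acts irreducibly. So $V$ contains every leading term of degree $s$. Applying the differences $\nabla_i=T_i^*-1$, we see that $V$ contains all the rational fields of $\cH_s$. Moreover $Q^*$ raises the degree of the field with Hamiltonian $y^{s+1}$. Hence $V$ contains every rational field of $\cH$, which proves the lemma for $d=0$.

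For $d\ge1$, by induction $A$ agrees on $\cH_{d-1}$ with some $A'\in\mathcal R$. Then $(A-A')X$ is a linear function of the constant fields $\nabla_1^i\nabla_2^{d-i}X$, and the case $d=0$ applies.
\end{proof}

\begin{proof}[Proof of Proposition \ref{corr}]
Affine maps will always be written with affine gates.

\emph{Exact inverses.} Take the $g_i$ of Lemma \ref{design} for the degree $2d+1$. For a loop $Z$ with error in $\cH_{2d+1}$, put $\mathcal N(Z)=\prod_{i\ge1}g_iZg_i^{-1}$. Its error is $C-\err(Z)$, where $C=\err\mathcal N(\emptyset)\in\cH_d$. So $\mathcal N(\mathcal N(\emptyset)Z)$ has error $-\err(Z)$. For a letter $\gamma$, put
\[\bar\gamma=\gamma^{-1}\,\mathcal N\big(\mathcal N(\emptyset)\,\gamma\,\gamma^{-1}\big),\]
so that $\gamma\bar\gamma$ is a loop with zero error. Proceeding letter by letter, every word $w$ has an exact inverse $\bar w$. If $w$ and $w'$ have the same value, then $w\bar w'$ is a loop with error $\err(w)-\err(w')$.

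For (ii), take $W=\prod_{i\ge1}w_iF\bar w_i$, where $w_i$ represents $g_i$ recentered at $z_0$.

If $Z$ is a loop, the loops $wZ\bar w$ and $w\bar Z\bar w$ have errors $\pm[w]^*\err(Z)$. By Lemma \ref{act}, we can therefore add $A(\err Z)$ to the error of any word by putting a loop in front of it. Below, we use finitely many maps $A$, depending only on $d$. Together with the $g_i$, they determine $\cP_d$. The words for the different $D_p$ have the same prefixes up to affine factors, so $d'$ does not depend on $\cP$.

\emph{Translations.} Let $X_1,X_2$ be the errors of $T_1,T_2$. Comparing $T_1T_2$ with $T_2T_1$ gives a loop with error $K(X_1,X_2)=\nabla_1X_2-\nabla_2X_1$. Using a linear right inverse of $K$ on its image, we modify the two words so that $K(X_1,X_2)=0$. Summing in $x$ and then in $y$, we find a polynomial field $\xi$ with $X_i=\nabla_i\xi$. Its divergence is periodic, hence constant.

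From now on we subtract $[w]^*\xi-\xi$ from the error of each word $w$. Errors remain divergence free, those of loops are unchanged, and the translations have error-free words.

\emph{Symmetrization.} Let $w$ have value $\gamma$ and error $X$. Suppose that $\sigma$ and $\gamma\circ\sigma\circ\gamma^{-1}$ have error-free words $s$ and $s'$. Comparing $sw$ with $ws'$ gives a loop with error $\sigma^*X-X$. Take finitely many such $\sigma$, a rational space known to contain $X$, and a projection $\varpi$ of this space onto its fields invariant under these $\sigma$. Then $X-\varpi X$ is a linear function of the fields $\sigma^*X-X$. So we can replace $X$ by $\varpi X$. We call this symmetrizing $w$ under these $\sigma$.

\emph{Linear gates.} Symmetrize a word for $-\id$ under $T_1,T_2$. Its error becomes constant, and we remove it by adding a constant to $\xi$. This does not affect the translations. Symmetrizing $R$ and $E_1$ under $T_1,T_2,-\id$ makes them error-free.

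For $D_p$, first symmetrize under $T_1$, which $D_p$ conjugates to $T_1^p$. The error no longer depends on $x$, and neither does that of the exact inverse. Within the fields independent of $x$, symmetrize this inverse under $T_2$ and $-\id$. It becomes error-free. The other affine gates are products of those already treated and of their exact inverses.

\emph{The gate $Q$.} It conjugates $T_1,T_2$ to integer affine maps, and it commutes with $(x,y)\mapsto(-x,y)$. After symmetrization, its error is $c\,\partial_y$ with $c$ constant. The two sides of $Q^8=D_2^{-1}\circ Q\circ D_2$ then have errors $8c\,\partial_y$ and $2c\,\partial_y$. We get a loop with error $6c\,\partial_y$, and we use it to remove $c\,\partial_y$. This proves (i).

For (iii), subtract the constant field $\xi'-\xi$ from the error of $S$. Then symmetrize $S$ under $T_1,T_2,-\id$, which have error-free words in both copies.
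\end{proof}

\paragraph{Balanced addresses}
An \emph{address} is a string $a\in\{\pm1\}^l$, and its \emph{code} is $c_a=\sum_{i=0}^{l-1}a_i\lambda^i$. A \emph{zigzag} replaces a node of type $\tau$ by a chain of $2K+1$ nodes of types $\tau,\tau^{-1},\dots,\tau$, numbered from $0$ to $2K$. The chain acts as the original node did.

\begin{lemm}\label{zig}
Given $N$ and $s\ge2$ nodes, there is $K\le(s+1)^{2N}$ such that the nodes of their zigzags can be given distinct addresses, of a common length $O(\log s)$, with the following property. For every polynomial $\phi$ of degree $\le N$, the sum of $\phi(c_a)$ over the even nodes of a zigzag is the same for all the zigzags. So is the sum over the odd nodes.
\end{lemm}
\begin{proof}
Choose $K$ with $s^N\mid K+1$ and $(s+1)^N\mid K$. Index the even nodes of a zigzag by $(y_1,\dots,y_N,y)$, with $y_j\in\Z/s$ and $y\in\Z/((K+1)s^{-N})$. In the $i$-th zigzag put $y_0=i-y_1-\dots-y_N$. The address lists the parity, $y$ and $y_0,\dots,y_N$, in blocks of fixed length. For the odd nodes do the same modulo $s+1$.

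The code is a sum of functions of one block each. So $\phi(c_a)$ is a sum of terms, each of which omits one of $y_0,\dots,y_N$. The other $N$ of these variables and $y$ are uniformly distributed, whatever $i$ is.
\end{proof}

\section{A circuit which simulates itself}\label{s3}

It is enough to prove the theorems for $2<r<3$. Fix an integer $k\ge21/(2r-4)$, so that $k\ge11$, and put
\[N=4k+3,\qquad\nu=8N+11,\qquad\theta=\lambda^n,\qquad\eta=\theta^k.\]
Let $d'$ be given by Proposition \ref{corr} for $d=N$. Put $N_1=2d'(N+1)$ and $\cP=\cP_N\cup\cP_{N_1}\cup\{2\}$. The absolute constant $\kappa$ is chosen in \S\ref{zoom}. Let $\lambda$ and $U$ be given by Proposition \ref{univ}. We add to $U$ a separate gate $J$ whose output is wired to its input, and we denote its move by $\ast$.

\begin{prop}\label{self}
Let $n$ be large. For each move $m$ of $U$, choose integers $j_1(m),\dots,j_\nu(m)\in[-10h,10h]$. Then $U$ simulates itself with the following properties, uniformly in these choices.
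\begin{enumerate}
\item[(a)] The paths have lengths between $2$ and $T$, where $T\asymp n^{4N+5}$. On a neighborhood of $B_m$, the derivatives of orders $1$ to $N+2$ of the frames are $\preceq\eta^{2/3}$. The Jacobians of the frames are constant, with a common modulus $\succeq\eta^2\theta^6$.
\item[(b)] For every divergence free $e$ of class $C^{N+1}$, there are polynomial fields $\xi_w$, indexed by the wires and all with the same constant divergence, such that for each move $m\colon w\to w'$,
\[\|(\cL e)_m-(\gamma_m^*\xi_{w'}-\xi_w)\|_{C^3}\le\theta\eta^{2}\,\|e\|_{C^{N+1}}.\]
They have bounded degree and depend linearly and continuously on $e$.
\item[(c)] As a formal sum of moves, the path of $m$ is $P_m+\sum_i j_i(m)(L_i-L'_i)$. Here $P_m$ does not depend on the chosen integers, and it contains $\mathsf m_i$ and $\mathsf m_i'$ equally often.
\end{enumerate}
\end{prop}

The inverse of a $2\times2$ matrix is its adjugate divided by its determinant. So (a) implies that every frame satisfies
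\begin{equation}\label{inv}
\|(D\psi)^{-1}\|_{C^{N+1}}\preceq\eta^{-4/3}\theta^{-6}\le\theta\eta^{-2}.
\end{equation}

We construct circuits $\Pi_0,\Pi_1,\Pi_2,H_n$. The first reproduces the moves of $U$, each of the others reproduces the preceding one, and $U$ will simulate $H_n$. We need no domains for the $\Pi_i$, and we call their variable $v$.

\subsection{Zooming}\label{zoom}
For a map $\gamma$, put $\gamma_\rho(v)=\rho\,\gamma(v/\rho)$. Let $\rho=8^{-i}$ and $\Lambda=D_2^i$. Linear gates are unchanged by this rescaling, and $Q_\rho=\Lambda^{-1}\circ Q\circ\Lambda$. The translation $(T_2)_\rho$ is a commutator of $\Lambda^{-1}\circ T_1\circ\Lambda$ and $\Lambda\circ E_1\circ\Lambda^{-1}$, and $(T_1)_\rho$ is its conjugate by $R$.

So every $\gamma_\rho$, $\gamma\in\cG$, is the value of a \emph{scaled word} of length $O(i)$. Each prefix of this word has value $A$ or $A\circ Q_\rho^{\pm1}$, where $A$ is affine, $\|DA\|=O(\rho^{-1/3})$ and $|A(0)|\le3/2$.

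To reproduce a fork, we must pull two small discs apart without distorting them. Put
\[\tilde Q(x,y)=(x,y+x^2-1),\quad G_1(x,y)=(x+\tfrac y2,y),\quad G_2(x,y)=(2x-\tfrac{5y}8,\tfrac y2).\]
The map $G=G_2\circ\tilde Q\circ G_1\circ\tilde Q$ is a product of gates, and it sends $\pm e_1$ to $\pm2e_1$. Its derivatives at these points are
\[A_+=\begin{pmatrix}1/4&-1/4\\3&1\end{pmatrix},\qquad A_-=\begin{pmatrix}5/4&1\\-1&0\end{pmatrix}.\]
Both have determinant $1$ and trace $5/4$, so each preserves a Hermitian norm.

Start from $\pm e_1+w_0$, and apply successively the maps $2^jG(2^{-j}\,\cdot)$, $j\ge0$. We get points $\pm2^je_1+w_j$ with
\[w_{j+1}=A_\pm w_j+O(2^{-j}|w_j|^2).\]
We fix $\kappa$ so small that the $w_j$ stay uniformly bounded for all complex $|w_0|\le3\kappa$. By Cauchy's estimates, so do their derivatives of any given order on $|w_0|\le2\kappa$.

Let $G'$ be the composition of the first three of these maps. We write $G'_\rho$ with scaled words. We define $\Pi_0$ by making the following replacements in $U$.
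\begin{itemize}
\item A gate $\gamma$ becomes the scaled word for $\gamma_\eta$.
\item A fork becomes $G'_\eta,G'_{8\eta},\dots,G'_{1/8}$, followed by a fork, followed on each branch by the inverse word. A join becomes the inverse circuit.
\item An identity node is put on each wire of $U$. The paths start and end at the entrances of these nodes.
\end{itemize}
The circuit $\Pi_0$ has $O(n^2)$ nodes, and it reproduces $U$ in the charts $v=\eta u$. Since $\rho\ge\eta$ throughout, its frames have the following property.
\begin{equation}\label{frames}
\parbox{0.85\textwidth}{They are bounded near $B_m$, and their derivatives of any given positive order are $O(\eta^{2/3})$. At forks and joins their values are $O(\eta)$-close to $\pm e_1$.}
\end{equation}

\subsection{Correcting twice}
Apply Proposition \ref{corr} with $d=N_1$ to $\Pi_0$. Replace each gate $\gamma$ by $\hat\gamma$. After each branch of a fork, and before each branch of a join, insert the loop $W$, where $F$ is the move in question and $z_0=\pm e_1$ accordingly. The forks and joins of $W$ are only used on one branch, and their other branch ends in a free wire. Finally replace every node by a zigzag, using Lemma \ref{zig} with degree $N$. This is $\Pi_1$. We identify its nodes with their addresses $a$.

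Next we make all the nodes of $\Pi_1$ of a given type share one node. Take one node of each type, and one more node $S$, the \emph{switchboard}. Wire every output port of the other nodes to its own input of $S$, and every input port to its own output of $S$. A point $v$ now travels together with an address $a$. If $\Pi_1$ has a wire from port $\pi$ of $a$ to port $\pi'$ of $a'$, the switchboard sends $(\pi,a,v)$ to $(\pi',a',v)$. This rule is injective, and we denote its inverse by $S^{-1}$.

Now apply Proposition \ref{corr} with $d=N$. Replace each gate $\gamma$ by $\hat\gamma$, and $S$ by $\hat S$. The gate letters of $\hat S$ are repeated on each of the parallel wires, one for each port. Write each linear gate other than $\id$ as a fixed product of gates $R$ and $E_c$. Finally replace each node of type $R$, $S$ or $S^{-1}$ by a zigzag, again by Lemma \ref{zig} with degree $N$, and call the new addresses $b$. This is $\Pi_2$. Its number of nodes does not depend on $n$.

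All the correcting words are independent of $n$. So \eqref{frames} still holds for $\Pi_1$ and $\Pi_2$.

\subsection{Storing the addresses in the plane}
Let $(\zeta,\zeta')$ be a basis of $\Z^2$, and consider a point
\[z=\theta^2(c_a\zeta+c'\zeta')+\theta^3v,\]
where $c'$ and $v$ are bounded and $a$ has length $l=O(\log n)$. The following circuit \emph{loads} $a$. Apply the linear map sending the basis to $(e_1,e_2)$, written with $R$ and $E_{\pm1}$, and then $D_\lambda^{-2n}$. Go through a binary tree of depth $l$, in which each stage is a fork followed, on the branch $\pm$, by $T_1^{\mp1}$ and $D_\lambda^{-1}$. On each leaf, undo all the linear maps. The point comes out on the leaf $a$, at the position $z-\theta^2c_a\zeta$. The inverse circuit \emph{stores} $a$ along $\zeta$.

We define $H_n$ from $\Pi_2$, representing the pair $(a,v)$ by $z=\theta^2c_ae_2+\theta^3v$.
\begin{itemize}
\item A gate $\id$, $E_c$, $T_i^{\pm1}$ or $Q^{\pm1}$ becomes its scaled word, with $\rho=\theta^3$ and $\Lambda=D_\lambda^{-n}$. These maps commute with the translations along $e_2$.
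\item A fork becomes $\Lambda^3$, a fork, and $\Lambda^{-3}$ on each branch. A join becomes the inverse circuit.
\item A node $b$ of type $R$ applies $R$, stores $b$ along $e_1+e_2$, enters a subcircuit, and then loads $b$. The subcircuit loads $a$ from the direction $e_1$ and stores it along $e_2$.
\item A node $b$ of type $S$ stores $b$ along $e_1+e_2$, enters a second subcircuit, and then loads $b$. At its input $\pi$ the subcircuit loads $a$. The leaf $(\pi,a)$ is wired to the leaf $(\pi',a')$ of the circuit which stores $a'$ at the output $\pi'$. Nodes of type $S^{-1}$ use the inverse subcircuit.
\end{itemize}
There is only one copy of each of these three \emph{shared subcircuits}. At each input port, one storing tree merges the wires of all the nodes $b$. At each output port, one loading tree separates them again.

For each move $m$ of $U$, choose a wire of $\Pi_1$ which its path uses once, and which no other path uses. Put a tuning node on the corresponding wire of the subcircuit $S$, with integers $j_i(m)$. Put another one on the corresponding wire of the subcircuit $S^{-1}$, with integers $-j_i(m)$.

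A wire of $H_n$ is described by boundedly many integers and strings of $O(\log n)$ bits, and the wiring is given by elementary arithmetic on them. So $(H_n)_n$ is regular. Our orbits stay in the prescribed domains: the gates $\id,E_c,Q^{\pm1}$ are applied at points of size $O(\theta)$, the forks and joins within $2\lambda$ of $\pm e_1$, and all positions have norm less than $7/4$. Composing with Proposition \ref{univ}, we obtain a simulation of $U$ by itself.

\subsection{Proof of Proposition \ref{self}}

\emph{Property (a).} The circuit $\Pi_1$ has $O(n^{4N+2})$ nodes. Each takes $O(n)$ moves of $H_n$, and each of those takes at most $n^2$ moves of $U$. Every frame, in $H_n$ or in $U$, is a frame of $\Pi_2$ followed by a polynomial map of bounded degree with coefficients $\preceq1$. So the bound on the derivatives follows from \eqref{frames}. The three successive charts have Jacobians of moduli $\eta^2$, $\theta^6$ and $\succeq1$, and all the moves preserve area.

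\emph{Property (c).} The word $\hat S$ contains $S$ exactly once more than $S^{-1}$, and this remains true after the zigzags. So the two tuning nodes of $m$ contribute $\sum_i j_i(m)(L_i-L_i')$ in total.

\emph{Property (b).} By Proposition \ref{univ}, $e$ induces on the moves of $H_n$ divergence free fields $\tilde e$, with $\|\tilde e\|_{C^{N+1}}\preceq\|e\|_{C^{N+1}}$. The field $(\cL e)_m$ is the sum of their pull-backs along the path of $m$ in $H_n$. Call a step of this path \emph{inner} if it lies in a shared subcircuit, and \emph{outer} otherwise. Consider the execution of one node of $\Pi_2$ on the input $v$.
\begin{itemize}
\item At an inner step the position is $z_0+c_b\zeta+\Psi(v)$, with $\Psi$ linear. The move, the vectors $z_0,\zeta$ and the map $\Psi$ depend on the subcircuit, its input port and $a$, but not on $b$.
\item At an outer step the position is $z_0+c_a\zeta+\Psi(v)$, where $a$ is the current address and $\deg\Psi\le2$. The move, $z_0$, $\zeta$ and $\Psi$ depend on the node and on the branch taken, but not on $a$. For a node $S^{\pm1}$, they depend on the input port before the subcircuit, and on the output port after it.
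\end{itemize}
We normalize by $\Psi(0)=0$, except for forks and joins of $\Pi_2$, where we take $\Psi(\pm e_1)=0$. In all cases the position is at distance $\preceq\theta$ from $z_0$.

At each step, replace $\tilde e$ by its Taylor polynomial of degree $N$ at $z_0$, which is divergence free. The bound \eqref{inv} also holds for the frames in $H_n$. So this replacement changes $(\cL e)_m$ in $C^3$-norm by
\[\preceq\theta^{N-2}\cdot\theta\eta^{-2}\|e\|_{C^{N+1}}=\theta^2\eta^2\|e\|_{C^{N+1}}.\]
It remains to prove that the new sum is exactly of the form $\gamma_m^*\xi_{w'}-\xi_w$. We work in the variable $v$.

\emph{The inner steps.} For one node $b$, they give an error in $\cH_N$ which is a polynomial of degree $\le N$ in $c_b$. By Lemma \ref{zig}, their total over a zigzag does not depend on which zigzag of that type is used. So for each address $a$, every gate has a well defined inner error, which is zero for the translations. For each wire of $\Pi_1$, the letters $S$ and $S^{-1}$ also have well defined inner errors. By Proposition \ref{corr}, there are constant fields $\xi_a$ such that the inner error of $\hat\gamma$ is $\gamma^*\xi_a-\xi_a$, and that of $\hat S$ is $\xi_{a'}-\xi_a$. Forks and joins have no inner step. Hence the inner errors telescope along the path.

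\emph{The outer steps.} Their total over $\hat S$ has the form $Y_\pi(c_a)+Y'_{\pi'}(c_{a'})$. Let $Z(c_a)$ be their total over the execution of a move of the node $a$ of $\Pi_1$, with map $\gamma$, from its port $\pi'$ to its port $\pi$. We assign to this move the error
\[Y'_{\pi'}(c_a)+Z(c_a)+\gamma^*Y_\pi(c_a).\]
This field lies in $\cH_{N_1}$ if $\gamma$ is affine. If $\gamma=Q^{\pm1}$, the same is true of the first two terms. To cover the third as well, we agree that $d'$ was chosen at least twice the largest degree of a prefix, as we may. The error is a polynomial of degree $\le N$ in $c_a$, whose coefficients depend only on the type of the node and on the branch.

By Lemma \ref{zig}, the total over a zigzag of $\Pi_1$ depends only on its type and branch. So Proposition \ref{corr} applies with $d=N_1$. There is one field $\xi$ with constant divergence such that each gate $\gamma$ of $\Pi_0$ contributes $\gamma^*\xi-\xi$, while forks and joins contribute zero. These terms telescope too.

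What remains at each end of the path is $\xi+\xi_a+Y'_{\pi'}(c_a)$, where $a$ is the node about to be entered and $\pi'$ its input port. We take for $\xi_w$ this field, pulled back by $v=\eta u$. Its divergence is $\dv\xi$. \qed

\section{Proof of Theorem \ref{A}: the surface case}\label{s4}

Fix $n$ large, then $\Delta>0$ very small, and put $\delta=\Delta h^{-\nu}$. Note that $T=o(h^\nu)$. Constants in the terms $O(\Delta^2)$ may depend on $n$.

Let $g$ be a $C^r$-perturbation of $U$. Let $t_m$ be the value of $\log|\det Dg_m|$ at the center of $B_m$. Let $\omega$ be the largest Lipschitz constant of the functions $\log|\det Dg_m|$. Put
\[q_i=\sum_{m\in L_i}t_m-\sum_{m\in L'_i}t_m.\]
We define $\cW$ as the set of perturbations satisfying the following conditions.
\begin{enumerate}
\item[(W1)] $e=e^\sharp+e^\flat$, where $\dv e^\sharp=0$, $\|e^\sharp\|_{C^{N+1}}<\eta^{-2}\Delta$ and $\|e^\flat\|_{C^r}<\Delta$.
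\item[(W2)] $|t_{\mathsf m_i}+t_{\mathsf m'_i}|<10\delta$ for all $i$, $|t_m|<10\delta$ for all other moves, and $t_\ast<-\delta$.
\item[(W3)] $|q_i-h^{i-1}\delta|<10\delta$ for $2\le i\le\nu$.
\item[(W4)] $T^2\omega<\delta/10$ and $\delta<|q_1|<4\delta-T^2\omega$.
\end{enumerate}
The last three conditions imply $t_m=O(\Delta/h)$ for every move. The set $\cW$ is $C^r$-open. It contains a smooth perturbation, obtained by composing each $\gamma_m$ with a suitable homothety.

For $g\in\cW$, take one of the simulations of Proposition \ref{self}, and let $\xi_w$ be the fields associated with $e^\sharp$. Let $\tilde\psi_w=\psi_w\circ\exp\xi_w$, where $\exp$ denotes the time one map. The \emph{renormalization} $g'$ is defined by
\[g'_m=\tilde\psi_{w'}^{-1}\circ g_{m_t}\circ\dots\circ g_{m_1}\circ\tilde\psi_w.\]
For $\Delta$ small it is a $C^r$-perturbation of $U$. We mark its data with primes.

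\begin{prop}\label{ren}
For every $g\in\cW$, the integers $j_i(m)$ can be chosen so that $g'\in\cW$.
\end{prop}
\begin{proof}
\emph{The Jacobians.} The charts $\tilde\psi_w$ have constant Jacobians with a common modulus. So $\log|\det Dg'_m|$ is the sum of the functions $\log|\det Dg_{m_j}|$ along the orbit. By (a) we get $\omega'\le\omega/2$. By (c),
\[t'_m=\beta_m+\sum_i j_i(m)\,q_i+O(T\omega),\qquad|\beta_m|\le10T\delta,\]
where $\beta_m$ does not depend on the chosen integers. The last term is $o(\delta)$, and we ignore it at first.

Take any target of modulus at most $h^\nu\delta$. By (W3) we can choose $j_\nu(m),\dots,j_2(m)$ successively, each of modulus at most $3h$, so as to come within $h\delta$ of the target. As $j_1(m)$ varies, $t'_m$ then runs through an arithmetic progression of step $|q_1|<4\delta$, which extends far beyond the target on both sides. So each $t'_m$ can be placed within $2\delta$ of any such target, independently of the other moves.

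Take the target $-5\delta$ for $\ast$, and $0$ for the other moves different from the $\mathsf m_i,\mathsf m'_i$. For $i\ge2$, give $\mathsf m_i$ and $\mathsf m'_i$ the opposite targets which would yield $q_i'=h^{i-1}\delta$. For $i=1$, give them the opposite targets which would yield $q'_1=0$, and then vary $j_1(\mathsf m_1)$. The number $q_1'$ runs through a progression of step $|q_1|$.
\begin{itemize}
\item If $|q_1|\le2.5\delta$, choose $q_1'\in[1.2\delta,3.7\delta]$.
\item Otherwise, choose $|q_1|/2\le|q'_1|\le|q_1|$. Of two consecutive terms surrounding $0$, one satisfies this.
\end{itemize}
Conditions (W2) and (W3) now hold with room to spare, and so does (W4), except for its upper bound in the second case. There, restoring the ignored term,
\[|q'_1|\le|q_1|+O(T\omega)<4\delta-T^2\omega/2\le4\delta-T^2\omega'.\]
Thus $g'$ satisfies (W2)--(W4). In particular $t'_m=O(\Delta/h)$.

\emph{Condition (W1).} For each frame $\psi$ of the path of $m$, write $e^\flat=A+B$, where $A$ is the Taylor polynomial of degree $2$ at the image of the center of $B_m$. By (a), we have $\|B\circ\psi\|_{C^r}\preceq\eta^{2r/3}\Delta$. By \eqref{inv} and the choice of $k$,
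\[\|\psi^*B\|_{C^r}\preceq\eta^{(2r-4)/3}\theta^{-6}\Delta\le\theta\Delta.\]
Let $X$ be the sum of the polynomial fields $\psi^*A$ along the path. Then $\|X\|_{C^{N+1}}\preceq\theta\eta^{-2}\Delta$.

The map $\gamma_m^{-1}\circ g'_m$ is the composition of $\exp\xi_w$, of the maps
\[\psi^{-1}\circ(\id+e)\circ\psi=\id+\psi^*(e^\sharp+A)+\psi^*B+O(\Delta^2),\]
and of $\exp(-\gamma_m^*\xi_{w'})$. The last term is estimated in $C^r$. Such a composition is the identity plus the sum of the increments, each precomposed with a map $C^r$-close to the identity.

The increments $\xi_w$, $\gamma_m^*\xi_{w'}$ and $\psi^*(e^\sharp+A)$ are of order $\Delta$ in $C^4$, so precomposition changes them by $O(\Delta^2)$ in $C^r$. It at most doubles the $C^r$-norms of the other increments. Applying (b) to $e^\sharp$, we obtain
\[e'_m=X+Y,\qquad\|Y\|_{C^r}\preceq\theta\Delta.\]

The function $\dv X$ is the sum of the functions $(\dv A)\circ\psi$. So its derivatives of orders $1$ to $N+1$ are $\preceq\eta^{2/3}\Delta$. At the center $(x_0,0)$ of $B_m$ it equals $t'_m-\dv Y+O(\Delta^2)$, which is $O(\Delta/h)$. Hence the field
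\[Z=\Big(\int_{x_0}^x\dv X(s,y)\,ds\Big)\partial_x\]
is $O(\Delta/h)$ in $C^{N+1}$. The decomposition $e'_m=(X-Z)+(Y+Z)$ satisfies (W1).
\end{proof}

\begin{prop}\label{sinks}
Every $g\in\cW$ has infinitely many sinks.
\end{prop}
\begin{proof}
Iterating Proposition \ref{ren} gives a sequence $g^{(s)}\in\cW$. The map $g^{(s)}_\ast$ is $C^1$-close to the rotation $J$, so it has a fixed point with non-real eigenvalues. By (W2) and (W4), the logarithm of their product lies in $(-11\delta,0)$. So this fixed point is a sink.

It corresponds to a sink of $g$, followed along a closed path of length at least $2^s$. The mean of $\log|\det Dg|$ on this sink lies in $(-11\delta\,2^{-s},0)$. These means are nonzero and tend to $0$, so infinitely many of the sinks are distinct.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Take a smooth $g\in\cW$. Factor each orientation preserving $g_m$, through a new wire, into two orientation reversing maps. Place large discs of the planes of the wires disjointly in $\R^2$. We obtain finitely many orientation reversing embeddings of disjoint closed discs, with disjoint images.

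By the disc theorem \cite[Ch.~8]{Hi}, they extend to a smooth diffeomorphism $f$ of $\R^2$ which is a reflection outside a compact set. Every closed surface has a diffeomorphism which is a reflection in some chart, and we replace it there by $f$. Every $C^r$-close diffeomorphism induces a perturbation of $U$ which is $C^r$-close to $g$, hence lies in $\cW$. We conclude by Proposition \ref{sinks}.
\end{proof}

\section{Proof of Theorem \ref{B}: higher dimensions}\label{s5}

Let $f$ be as above and $s=\dim M-2$. Let $\sigma$ be a reflection of $\R^s$, and put $F(z,y)=(f(z),\epsilon\,\sigma y)$. This diffeomorphism preserves the orientation. So its restriction to a large ball extends to a diffeomorphism of $M$ isotopic to the identity.

Consider a $C^r$-small perturbation, and cut it off near the boundary of the ball, so that it equals $F$ outside. For $\epsilon$ small, the plane $\{y=0\}$ is $3$-normally attracting for $F$. By the persistence of normally hyperbolic manifolds \cite{HPS}, the perturbation has a normally attracting invariant graph, $C^r$-close to this plane. The dynamics on the graph projects to a map $C^r$-close to $f$. That map has infinitely many sinks, far from the cut-off region, and they are sinks of the perturbation. \qed

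\appendix
\section{Proof of Proposition \ref{univ}}\label{app}

We use the following classical fact \cite{Ben,MSG}. If an injective function and its inverse are computable, then a reversible one-tape Turing machine replaces the argument by the value, leaving no other trace, with a polynomial overhead in time. One such machine serves for all functions, if the two programs are written on its tape.

\paragraph{Tapes as points}
We follow \cite{Mo}. Fix a power $\mu$ of $1/64$ with $10\mu<\kappa$. Consider a finite tape of bits $\pm1$. Put a real number $z_1$ in the cell just beyond its right end, and a real number $z_2$ in the cell just beyond its left end. If $\epsilon_i$ is the content of the $i$-th cell to the right of the head, we represent the configuration by
\[(x,y)=\Big(\sum_{i\ge0}\epsilon_i\mu^i,\ \sum_{i\ge1}\epsilon_{-i}\mu^i\Big).\]
This point is an affine function of $z=(z_1,z_2)$.

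The states of the machine are wires. A fork reads a bit, $T_1^{\pm2}$ rewrites it, and a join merges two states which the bit distinguishes. To move the head to the right, use a fork, then $T_1^{\mp1},T_2^{\pm1},R$ on the branch $\pm$, then a join, $R$ and $D_{1/\mu}$. The inverse circuit moves it to the left. So every reversible Turing machine is a circuit. We code its symbols by palindromic blocks of $\ell$ bits, and we put $\lambda=\mu^\ell$.

\paragraph{The tape}
The tape has $L\asymp h$ symbols, with $6\mid L$. In the middle is a workspace, which holds the algorithm describing $(H_n)_n$, the numbers $n$ and $L$, and the name of the current wire of $H_n$. To its right are $\nu$ zones for each tuning node, divided by separators. The $i$-th zone consists of $11h+j_i$ blanks, a marker, and $11h-j_i$ blanks. To the left of the workspace is the mirror image of these zones. With the head in a fixed position and state, this defines the chart $\psi_w$ of each wire $w$ of $H_n$.

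\paragraph{One move}
The machine finds the type of the next node, acts on $z$ as described below, and replaces the name of the wire by that of the next one. The last operation is reversible because the wiring is computable in both directions. For large $n$ these computations fit in the workspace.
\begin{itemize}
\item With the head on $z_1$, we have $x=z_1$ and $y=\mathrm{const}+\mu\lambda^Lz_2$, with $|y|\le2\mu$. So forks, joins and $T_1^{\pm1}$ act directly on $z$.
\item The map $D_{1/\mu}\circ R$ mirrors the tape. The machine then reverses the workspace. The effect on $z$ is $R$. This also provides $T_2^{\pm1}$.
\item If $|z_1|\le2\lambda$, translations write a new symbol at the right end, and $z_1$ becomes $z_1/\lambda$. Erasing a symbol at the left end in the same way changes $z_2$ into $\lambda z_2$. The machine shifts the content of the tape by one symbol. The effect on $z$ is $D_\lambda^{-1}$, and the inverse routine gives $D_\lambda$.
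\item Adding $\mu cx$ or $\pm\mu x^2$ to $y$ is conjugate to $E_c$ or $Q^{\pm1}$ by a fixed power of $D_2$. With the head on $z_1$, this adds $\lambda^{-L}cz_1$ or $\pm\lambda^{-L}z_1^2$ to $z_2$. The machine applies $D_\lambda^{L/2}$ or $D_\lambda^{L/3}$ before, and its inverse after. The effect on $z$ is $E_c$ or $Q^{\pm1}$. This is allowed because $|z|\le\lambda^{n/2}\ll\lambda^L$.
\item At a tuning node, the machine finds its zones by moving a flag along the separators. It crosses the $i$-th zone using one special state before the marker and another after it. The cycles $L_i$ and $L'_i$ are the crossings of one blank in these two states. We insert in them identity gates $\mathsf m_i$ and $\mathsf m'_i$.
\end{itemize}
These finitely many routines do not depend on $(H_n)_n$, and they define $U$. A move takes at most $L^2(\log n)^{O(1)}\le n^2$ steps, and all the scaling factors are $2^{O(\sqrt n)}$. This gives property 1.

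Outside the last routine, a zone is only crossed or shifted, from one end to the other, in a state determined by the routine and the last symbol read. Th
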